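\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{problem}[theo]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\db}{\bar\partial}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\vol}{{\rm vol}\,}
\newcommand{\reg}{{\rm reg}}
\newcommand{\I}{\sqrt{-1}}

\begin{document}

\title[Collapsing of steady K\"ahler-Ricci solitons]{Collapsing of steady K\"ahler-Ricci solitons with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete steady gradient K\"ahler-Ricci soliton with positive Ricci curvature is never $\kappa$-noncollapsed in Perelman's sense, in any dimension. More precisely, a $\kappa$-noncollapsed soliton whose Ricci curvature is nonnegative outside a compact set either is Ricci-flat with Euclidean volume growth, or has an open subset swept out by compact Calabi-Yau manifolds of dimension at least two. The main tool is a version of Kodaira's stability theorem for singular Gromov-Hausdorff limits.
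\end{abstract}

\maketitle

\section{Introduction}

Steady solitons are natural candidates for singularity models of the Ricci flow, and by Perelman's work \cite{Pe} only the noncollapsed ones can occur. In this paper a \emph{steady K\"ahler-Ricci soliton} is a complete connected K\"ahler manifold $(M,g,J)$ of complex dimension $n$, with a function $f$ such that $\Ric=\nabla^2f$. Positively curved examples were found by Cao \cite{Ca} and by Apostolov and Cifarelli \cite{AC}, among others.

There are two notions of noncollapsing. The metric is \emph{$\kappa$-noncollapsed} if for all balls
\begin{equation}\label{weak}
|\Rm|\le r^{-2}\ \text{on}\ B(x,r)\quad\Longrightarrow\quad \vol B(x,r)\ge\kappa r^{2n}.
\end{equation}
It is \emph{strongly $\kappa$-noncollapsed} if the same volume bound already follows from the scalar curvature bound $R\le r^{-2}$ on $B(x,r)$.

Deng and Zhu \cite{DZ1} proved that no steady K\"ahler-Ricci soliton with positive sectional curvature satisfies (\ref{weak}). In \cite{DZ2} they weakened the hypothesis to nonnegative bisectional curvature and positive Ricci curvature; see \cite{Li} for ancient solutions. In these results $R$ controls $|\Rm|$, so the two notions agree. For the strong notion, Deng and Zhang have recently removed all curvature hypotheses.

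\begin{theo}[{\cite[Theorem 1.2]{DZh}}]\label{DZh}
A strongly $\kappa$-noncollapsed steady K\"ahler-Ricci soliton is Ricci-flat.
\end{theo}

They also showed that (\ref{weak}) suffices when $n=2$, improving a result of Chow, Deng and Ma \cite{CDM}. It does not suffice when $n\ge3$: as they observed, the product of a cigar and a compact non-flat Ricci-flat manifold satisfies (\ref{weak}) and has $\Ric\ge0$. So for the notion used by Deng and Zhu and for $n\ge3$, some hypothesis is needed. As far as we know, the following question has remained open.

\begin{problem}
Can a steady K\"ahler-Ricci soliton with positive Ricci curvature be $\kappa$-noncollapsed?
\end{problem}

We show that it cannot.

\begin{theo}\label{main}
In every dimension, a steady K\"ahler-Ricci soliton with positive Ricci curvature is not $\kappa$-noncollapsed for any $\kappa>0$.
\end{theo}

We assume neither a bound on the curvature tensor nor the existence of a critical point of $f$. Theorem \ref{main} follows from a dichotomy, which says that compact Calabi-Yau submanifolds are present in every example like that of Deng and Zhang.

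\begin{theo}\label{dichotomy}
Let $(M,g,f)$ be a $\kappa$-noncollapsed steady K\"ahler-Ricci soliton with $\Ric\ge0$ outside a compact set. Then one of the following holds.
\begin{enumerate}
\item[(a)] $(M,g)$ is Ricci-flat and has Euclidean volume growth.
\item[(b)] For some $m$ with $2\le m\le n$, there are a complex manifold $U$, a local biholomorphism $\iota:U\to M$, and a proper holomorphic submersion of $U$ onto a ball in $\C^{n-m}$. The fibers are compact K\"ahler $m$-folds with vanishing real first Chern class, and $\Ric$ has real rank at most $2n-2m$ at every point of $M$.
\end{enumerate}
\end{theo}

\begin{cor}\label{cor}
Let $(M,g,f)$ be a steady K\"ahler-Ricci soliton with K\"ahler form $\omega$ and with $\Ric\ge0$ outside a compact set.
\begin{enumerate}
\item[(i)] If it is $\kappa$-noncollapsed and not Ricci-flat, then $\Ric$ has real rank at most $2n-4$ everywhere.
\item[(ii)] Suppose that $M$ is Stein, or that $\omega\wedge\omega$ is exact. Then $g$ is $\kappa$-noncollapsed for some $\kappa>0$ if and only if it is Ricci-flat with Euclidean volume growth.
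\end{enumerate}
\end{cor}

The bound $2n-4$ is attained for every $n\ge3$ (cf. Appendix). We do not know whether the alternative between (a) and a family of compact Calabi-Yau submanifolds persists with no hypothesis on the Ricci curvature.

In view of Theorem \ref{DZh}, the task is to understand a soliton which is noncollapsed, but not strongly so. It contains balls which collapse with bounded Ricci curvature. By the rescaling theorem of Kapovitch and Wilking \cite{KW}, suitable blow-ups converge without collapsing to $\RR^k\times K$, where $K$ is compact, Ricci-flat and possibly singular. Passing to local covers, we remove all parallel one-forms from $K$. If only a point is left, then (\ref{weak}) fails. Otherwise we show that $K$ persists as a compact complex submanifold, on which the plurisubharmonic function $f$ has to be constant.

For smooth limits this persistence goes back to Kodaira \cite{Ko}. Our limit is singular and unpolarized, so instead of a submanifold we deform the Koszul differential of its approximate defining functions. The resulting equation has an algebraic nonlinearity, and its linear theory involves only the Ricci curvature. The iteration is modelled on Kuranishi's method \cite{Ku}. Twisted Dolbeault differentials of this kind appear in Block's work \cite{Bl}, and the harmonic oscillator attached to a Koszul complex appears in Bismut and Lebeau \cite{BL}.

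Section 2 collects facts on solitons and limit spaces. The stability theorem is proved in Section 3, and the blow-ups are studied in Section 4. Section 5 contains the proofs of the results above.

\section{Preliminaries on solitons and limit spaces}

A steady soliton satisfies Hamilton's identities \cite{Ha}
$$R+|\nabla f|^2={\rm const},\quad \nabla R=-2\Ric(\nabla f),\quad \Delta R+\langle\nabla f,\nabla R\rangle=-2|\Ric|^2 .$$
Since $R\ge0$ by \cite{Ch}, the field $\nabla f$ is bounded, and $R>0$ unless $g$ is Ricci-flat. If $\varphi_s$ is the flow of $\nabla f$, then $g(t)=\varphi_{-t}^*g$ is a Ricci flow. We will use (\ref{weak}) only through the following weaker, parabolic condition:
\begin{equation}\label{parabolic}
|\Rm_{g(t)}|\le r^{-2}\ \text{on}\ B(x,r)\times[-r^2,0]\ \Longrightarrow\ \vol B(x,r)\ge\kappa r^{2n}.
\end{equation}
Thus our results also hold for the definition of $\kappa$-noncollapsed flows.

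\begin{defi}
A sequence $(N_i,g_i,J_i,q_i)$ of pointed connected K\"ahler $n$-folds is \emph{admissible} if $0\le\Ric_{g_i}\le\epsilon_ig_i$ with $\epsilon_i\to0$, and for each $A$ the closed ball $\overline B(q_i,A)$ is compact for large $i$. It is \emph{collapsed} if $\vol B(q_i,1)\to0$, and \emph{noncollapsed} if these volumes have a positive lower bound.
\end{defi}

We pass to subsequences without mention, and write $X$ for the pointed Gromov-Hausdorff limit of an admissible sequence. We need the following results. They are local, so the $N_i$ need not be complete.

\begin{enumerate}
\item[(L1)] \cite{CC2} Some tangent cone of $X$ is a Euclidean space $\RR^l$, and $l<2n$ in the collapsed case. In the noncollapsed case the volume measures converge to the Hausdorff measure $\mathcal H^{2n}$.

\item[(L2)] \cite{An,CC2,CN} In the noncollapsed case the regular set $X^\reg$ is open and connected, and is a smooth Ricci-flat K\"ahler manifold. Its complement has Hausdorff codimension at least four. On compact subsets of $X^\reg$, the structures $(g_i,J_i)$ converge in $C^{1,\alpha}$.

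\item[(L3)] \cite{CC1} Suppose $X=\RR^k\times K$. If $K$ contains a line, it splits off a factor $\RR$. For every $A$ there are harmonic maps $B(q_i,A)\to\RR^k$ which converge uniformly to the projection.

\item[(L4)] \cite[Theorem 5.1]{KW} If $X=\RR^k$ with $k<2n$, then there are $\lambda_i\to\infty$ and $q_i'\in B(q_i,1)$ such that $(N_i,\lambda_i^2g_i,q_i')$ converges to $\RR^k\times K$, where $K$ is compact and is not a point.

\item[(L5)] \cite{Gi,AGS,JLZ} Suppose that the sequence is noncollapsed and $X=\RR^k\times K$, with $K$ compact and not a point. Then $K$, with its Hausdorff measure, is an ${\rm RCD}(0,2n-k)$ space. In particular its Laplacian has discrete spectrum and Lipschitz eigenfunctions, its heat kernel at time one is bounded, and a continuous Sobolev function with $|\nabla w|\le c$ a.e.\ is $c$-Lipschitz.
\end{enumerate}

On $N_i$ we also use the standard consequences of $\Ric\ge0$: volume comparison, the Cheng-Yau gradient estimate, the mean value inequality, and the local Sobolev inequality \cite{SC}. In the situation of (L5) we have $X^\reg=\RR^k\times K^\reg$.

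\begin{lem}\label{K}
Let $K$ be as in {\rm(L5)}.
\begin{enumerate}
\item[(a)] If $K^\reg$ has no nonzero parallel one-form, then there is $c_K>0$ such that $\int|\nabla\gamma|^2\ge c_K\int|\gamma|^2$ for all one-forms $\gamma\in W^{1,2}(K^\reg)$.
\item[(b)] Otherwise, there is a Lipschitz map $K\to S^1$ with no continuous lift to $\RR$.
\end{enumerate}
\end{lem}

\begin{proof}
By the codimension bound there are $\chi_j\in C_c^\infty(K^\reg)$ with $0\le\chi_j\le1$ and $\int|\nabla\chi_j|^2\to0$, which are eventually equal to $1$ on each compact subset of $K^\reg$. This has three consequences. First, functions in $W^{1,2}(K^\reg)$ belong to $W^{1,2}(K)$, as one sees by truncating and multiplying by $\chi_j$. Second, if $w$ is bounded and smooth on $K^\reg$ and $\Delta w\ge h$ there, with $h$ bounded, then testing with $\chi_j^2(w+\sup|w|)$ gives $w\in W^{1,2}(K)$, and the inequality holds weakly on $K$. Third, $\int Yw=0$ if $Y$ is parallel and $w$ is Lipschitz.

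(a) Suppose $\|\gamma_l\|_2=1$ and $\|\nabla\gamma_l\|_2\to0$. Then $|\gamma_l|$ is bounded in $W^{1,2}(K)$, so it subconverges in $L^2(K)$. The local limit of $\gamma_l$ on $K^\reg$ is therefore a parallel form of norm one, a contradiction.

(b) Let $\alpha$ be a real parallel one-form of unit length, with dual field $Y$. If $\phi$ is an eigenfunction on $K$, then $Yφ$ is bounded and satisfies the same equation on $K^\reg$, hence on $K$. So $Y$ acts as a skew-Hermitian operator on each complex eigenspace. We obtain an orthonormal basis with
$$\Delta\phi_l=-\mu_l\phi_l,\qquad Y\phi_l=\I\sigma_l\phi_l,\qquad \sigma_l\in\RR .$$
Here $\mu_l-\sigma_l^2=\int|d\phi_l-\I\sigma_l\phi_l\alpha|^2\ge0$. For $w=\sum c_l\phi_l\in W^{1,2}(K)$ and $\lambda\in\RR$,
\begin{equation}\label{magnetic}
\int|dw-\I\lambda w\alpha|^2=\sum|c_l|^2\big(\mu_l-\sigma_l^2+(\sigma_l-\lambda)^2\big).
\end{equation}

Let $0<\epsilon<1$. Choose $\chi=\chi_j$ with $\int|\nabla\chi|^2\le\frac\epsilon2\int\chi^2$, and a smooth compact domain $\Omega\subset K^\reg$ containing its support. The group $H^1(\Omega,\RR)/2\pi H^1(\Omega,\mathbb Z)$ is a compact torus, so $\lambda[\alpha]$ comes arbitrarily close to the lattice for suitable $\lambda\ge2$. Representing a basis of $H^1(\Omega,\RR)$ by fixed smooth forms, we find $\lambda\ge2$ and a smooth map $\vartheta:\Omega\to\RR/2\pi\mathbb Z$ with $|d\vartheta-\lambda\alpha|^2\le\epsilon/2$. For $w=\chi e^{\I\vartheta}$, the left side of (\ref{magnetic}) is at most $\epsilon\int|w|^2$. Hence some member $\phi$ of the basis satisfies $\mu-\sigma^2\le\epsilon$ and $\sigma\ge1$.

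The form $\psi=d\phi-\I\sigma\phi\alpha$ is bounded. Since $K^\reg$ is Ricci-flat and $\alpha$ is parallel, $\nabla^*\nabla\psi=\mu\psi$ and $\nabla_Y\psi=\I\sigma\psi$. Therefore
$$\tfrac12\Delta|\psi|^2=|\nabla\psi|^2-\mu|\psi|^2\ge(\sigma^2-\mu)|\psi|^2\ge-|\psi|^2 .$$
This holds weakly on $K$, so $|\psi|^2\le e^2e^{\Delta}|\psi|^2\le C\int|\psi|^2\le C\epsilon$, where $C$ depends only on $K$. As $d|\phi|^2=2{\rm Re}(\bar\phi\psi)$, the function $|\phi|$ is $\sqrt{C\epsilon}$-Lipschitz. Its $L^2$ norm is one, so it has no zeros when $\epsilon$ is small. If $\phi/|\phi|=e^{\I w}$ with $w$ real and continuous, then $w$ is Lipschitz and $Yw=\sigma\ge1$. This contradicts $\int Yw=0$.
\end{proof}

\section{A stability theorem for singular limits}

In this section we prove the following result, which does not use the soliton equation.

\begin{theo}\label{stability}
Let a noncollapsed admissible sequence converge to $X=\RR^k\times K$, where $K$ is compact and not a point, and $K^\reg$ has no nonzero parallel one-form. Then $k=2a$ with $a\le n-2$, and for large $i$ an open subset of $N_i$ admits a proper holomorphic submersion onto a ball in $\C^a$.
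\end{theo}

The parallel one-forms on $X^\reg$ are exactly the constant forms on $\RR^k$, and $J$ preserves them. So $k=2a$ and $X^\reg=\C^a\times K^\reg$ as K\"ahler manifolds. If $a=n-1$, then $K$ is smooth by (L2), and is a flat torus, which has parallel forms. Thus $a\le n-2$. If $a=0$, then $N_i$ is compact for large $i$ and we take the constant map. From now on $a\ge1$, and $y=(y_1,\dots,y_a)$ denotes the projection $X\to\C^a$, with $y=0$ at the base point.

We fix a large number $L\ge10({\rm diam}K+3)$, to be chosen later, and write $B_r=B(q_i,r)$ and $B=B_{4L}$. \emph{The constants $c,C$ below depend only on $X$, and not on $L$ or $i$. All statements hold for $i$ large, depending on $L$.} Since $X$ has a cocompact isometry group, (L1) shows that unit balls centered in $B_{5L}$ have volume at least $c$. They therefore satisfy a uniform Sobolev inequality.

By (L3) there are harmonic maps $z:B_{10L}\to\C^a$ converging uniformly to $y$. The gradient estimate gives $|\nabla z|\le C$ on $B_{5L}$. The convergence is $C^1$ on compact subsets of the regular set, so volume convergence gives $\|\db z\|_{L^2(B_{5L})}\to0$. Each $\db z_j$ is annihilated by the Hodge Laplacian, so $|\db z_j|^2$ is subharmonic. By the mean value inequality,
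\begin{equation}\label{eps}
\varepsilon=\varepsilon(i):=\sup_B|\db z|\longrightarrow0 .
\end{equation}
Note also that
\begin{equation}\label{proper}
\{p\in B:|z(p)|\le1\}\subset B_{{\rm diam}K+2}.
\end{equation}

Consider the graded commutative algebra
$$\mathcal A=\Omega^{0,*}(B)\otimes\Lambda[\xi_1,\dots,\xi_a],$$
in which a $(0,q)$-form has degree $q$ and $\xi_j$ has degree $-1$. We declare the $\xi_j$ orthonormal and parallel, and write $\|\cdot\|$ for the supremum norm on $B$. Let $\partial_j=\partial/\partial\xi_j$, an odd derivation of degree one, and put
$$Q=\db+\sum z_j\partial_j,\qquad D=Q+Q^*,\qquad\Box=QQ^*+Q^*Q .$$
The operator $Q^2=\sum(\db z_j)\partial_j$ has order zero and norm at most $C\varepsilon$, and $D^2=\Box+Q^2+(Q^2)^*$. The adjoint of $\sum z_j\partial_j$ is multiplication by $\sum\bar z_j\xi_j$. Taking anticommutators, we get
\begin{equation}\label{weitz}
\Box=\tfrac12(\nabla^*\nabla+\Ric)+|z|^2+W+W^*,
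\end{equation}
where $W$ is multiplication by $\sum(\db\bar z_j)\xi_j$, so that $|W|\le C$. We have used that the Weitzenb\"ock term on $(0,q)$-forms of a K\"ahler manifold is the Ricci tensor acting as a derivation.

\begin{lem}\label{gap}
Every compactly supported $\gamma\in\mathcal A^1$ satisfies
$$\|Q\gamma\|_2^2+\|Q^*\gamma\|_2^2\ge c\|\gamma\|_2^2 .$$
\end{lem}

\begin{proof}
We first work on $X^\reg$, with $y$ in place of $z$. Let $\gamma\in W^{1,2}(X^\reg)$ have degree one and bounded support. The quadratic form of (\ref{weitz}) is $H(\gamma)+\frac12\int|\nabla^K\gamma|^2$, where
$$H(\gamma)=\int\tfrac12|\nabla^{\C^a}\gamma|^2+|y|^2|\gamma|^2+\langle(W+W^*)\gamma,\gamma\rangle .$$
Write $\gamma=\sum\gamma_q$, where $\gamma_q$ has form degree $q$ along $K$, and hence degree $1-q$ in the variables $d\bar y_j,\xi_j$. Both parts of the quadratic form are diagonal in $q$.

By the uncertainty inequality on $\RR^{2a}$, the first two terms of $H(\gamma_q)$ contribute at least $\sqrt2\,a\|\gamma_q\|_2^2$. The algebra generated by the $d\bar y_j,\xi_j$ is a tensor product of $a$ factors with bases $1,\xi_j,d\bar y_j,d\bar y_j\xi_j$, and $|d\bar y_j|=\sqrt2$. On the $j$-th factor, the corresponding summand of $W+W^*$ has eigenvalues $\pm\sqrt2$ in degree zero, and vanishes in degrees $\pm1$. Therefore $H(\gamma_1)\ge0$, and $H(\gamma_q)\ge\sqrt2\|\gamma_q\|_2^2$ for $q\ne1$. Applying Lemma \ref{K}(a) to $\gamma_1$ on almost every slice, we see that the quadratic form is at least $2c\|\gamma\|_2^2$, where $2c=\min\{\sqrt2,c_K/2\}$.

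Suppose that the lemma fails with this $c$, for sections $\gamma^{(i)}$ of $L^2$ norm one and infinitely many $i$. By (\ref{weitz}) they are bounded in $W^{1,2}$, hence in $L^{2n/(n-1)}$. So their $L^2$ norms on sets of small volume are uniformly small. By (L1) and (L2) they converge, weakly in $W^{1,2}_{\rm loc}(X^\reg)$ and strongly in $L^2_{\rm loc}(X^\reg)$, to a section $\gamma$ as above with $\|\gamma\|_2=1$. The integrals of the terms of order zero converge, and the gradient term is lower semicontinuous. So the quadratic form of $\gamma$ is at most $c$, a contradiction.
\end{proof}

\begin{lem}\label{sup}
Let $P$ be $\Box$ or $D^2$. If smooth sections satisfy $Pw=H_0+DH_1$ on $B(p,1)\subset B$, then
$$|w(p)|\le C\Big(\|w\|_{L^2(B(p,1))}+\sup_{B(p,1)}(|H_0|+|H_1|)\Big).$$
\end{lem}

\begin{proof}
We have $P=\frac12\nabla^*\nabla+|z|^2+P_0$, with $P_0$ of order zero and $|P_0|\le C$. Also $|Dw|\le C(|\nabla w|+|z||w|)$ for every section $w$. Take $b>\sup(|H_0|+|H_1|)$ and put $v=(|w|^2+b^2)^{1/2}$, so that $|\nabla v|\le|\nabla w|$. Test the equation with $\chi^2v^{\nu-2}w$, where $\nu\ge2$ and $\chi\geq0$ is a cutoff function, and move $D$ onto the test section. This gives
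\begin{align*}
\int\chi^2v^{\nu-2}\big(\tfrac12|\nabla w|^2+|z|^2|w|^2\big)\le{}&C\nu\int\chi(\chi+|\nabla\chi|)v^{\nu-1}\big(|\nabla w|+|z||w|\big)\\
&+C\int\chi(\chi+|\nabla\chi|)v^\nu .
\end{align*}
Young's inequality absorbs the terms containing $|\nabla w|$ and $|z||w|$, and we obtain
$$\int|\nabla(\chi v^{\nu/2})|^2\le C\nu^4\int(\chi^2+|\nabla\chi|^2)v^\nu .$$
The constant does not depend on the size of $z$. Moser iteration with the uniform Sobolev inequality proves the lemma.
\end{proof}

Next we solve $QT=E$ approximately for almost closed $E$. It is important that the domain does not shrink.

\begin{lem}\label{homotopy}
One can choose $L$ and $\eta>0$ so that for large $i$ there is a complex linear map $h$, from the bounded elements of $\mathcal A^1$ to $\mathcal A^0$, with $\|hE\|\le C_1\|E\|$ and
$$\|E\|\le\Lambda,\quad\|QE\|\le\eta\Lambda\qquad\Longrightarrow\qquad\|E-QhE\|\le\Lambda/4 .$$
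The constants $C_1$ and $\eta$ are independent of $i$.
\end{lem}

\begin{proof}
Away from $z=0$ there is an algebraic homotopy of Bochner-Martinelli type. Fix smooth functions $s_j$ on $\C^a$ equal to $\bar y_j/|y|^2$ for $|y|\ge1$, and put
$$s=\sum s_j(z)\xi_j,\qquad\beta=1-Qs,\qquad\Theta=\beta^{n+1},\qquad u=s\sum_{l=0}^n\beta^l .$$
These are bounded by $C$. The element $\beta$ is even, $u$ has degree $-1$, and $Q\beta=-Q^2s$. Hence
\begin{equation}\label{BM}
|Q\Theta|+|1-\Theta-Qu|\le C\varepsilon .
\end{equation}
Where $|z|>1$, the element $\beta=-\db s$ has form degree one, so $\Theta=0$ there.

Let $\|E\|\le\Lambda$ and $F=\Theta E$. By (\ref{proper}), $F$ is supported in $B_L$ and $\|F\|+\|F\|_2\le C\Lambda$. The operator $\Box$ preserves the degree. So by Lemma \ref{gap} there is a unique $\gamma\in W_0^{1,2}(B)$ of degree one with $\Box\gamma=F$. It is smooth in $B$, and
$$\|\gamma\|_2+\|Q\gamma\|_2+\|Q^*\gamma\|_2\le C\Lambda .$$
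Lemma \ref{sup} gives $|\gamma|\le C\Lambda$ on $B_{4L-1}$, and therefore $|D^2\gamma|\le C\Lambda$ there. Apply the lemma again to $D^2(D\gamma)=D(D^2\gamma)$. Since $Q\gamma$ and $Q^*\gamma$ have different degrees, we get
\begin{equation}\label{Dgamma}
|Q\gamma|+|Q^*\gamma|\le C\Lambda\quad\text{on }B_{3L}.
\end{equation}
Take a cutoff function $\chi\in C_c^\infty(B_{2L})$ with $\chi=1$ on $B_L$ and $|\nabla\chi|\le C/L$, and define
$$hE=uE+\chi Q^*\gamma .$$
This is linear in $E$, and $\|hE\|\le C_1\Lambda$.

Now assume also $\|QE\|\le\eta\Lambda$, with $\eta\le1$. Put $w=Q^*Q\gamma=F-QQ^*\gamma$. By the Leibniz rule and $\chi F=\Theta E$,
\begin{equation}\label{remainder}
E-QhE=(1-\Theta-Qu)E+u\,QE-\db\chi\wedge Q^*\gamma+\chi w .
\end{equation}
The first three terms are bounded by $C(\varepsilon+\eta+L^{-1})\Lambda$. For the last one, note that $Qw=QF-Q^2Q^*\gamma$ and $Q^*w=(Q^2)^*Q\gamma$. By (\ref{BM}) and (\ref{Dgamma}),
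\begin{equation}\label{Dw}
|Qw|+|Q^*w|\le C(\varepsilon+\eta)\Lambda\quad\text{on }B_{3L}.
\end{equation}
Take a cutoff function $\chi_1\in C_c^\infty(B_{3L})$ with $\chi_1=1$ on $B_{2L+1}$ and $|\nabla\chi_1|\le C/L$. Since $\vol B\le CL^{2n}$,
$$\|\chi_1w\|_2^2=\int\langle Q(\chi_1^2w),Q\gamma\rangle\le C\Lambda\big(L^n(\varepsilon+\eta)\Lambda+L^{-1}\|\chi_1w\|_2\big).$$
Thus $\|\chi_1w\|_2\le C(L^{-1}+L^{n/2}\sqrt{\varepsilon+\eta})\Lambda$. By (\ref{Dw}) and Lemma \ref{sup}, applied to $D^2w=D(Dw)$, the same bound holds for $|w|$ on $B_{2L}$. So (\ref{remainder}) gives
$$\|E-QhE\|\le C\big(L^{-1}+L^{n/2}\sqrt{\varepsilon+\eta}\big)\Lambda .$$
Choose first $L$ large, then $\eta$ small, and then $i$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
For $T=(T_1,\dots,T_a)$ with $T_j\in\mathcal A^0$, consider the odd derivation $Q_T=Q+\sum T_k\partial_k$, and put
\begin{equation}\label{E}
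E_j(T)=Q_T(z_j+T_j)=\db z_j+QT_j+\sum_kT_k\partial_kT_j .
\end{equation}
The derivations $Q_T^2$ and $\sum E_k\partial_k$ both vanish on $\Omega^{0,*}$ and send $\xi_j$ to $E_j$, so they are equal. Applying them to $z_j+T_j$ gives the Bianchi identity
$$QE_j=\sum_k(E_k\partial_kT_j-T_k\partial_kE_j).$$
For tuples, let $\|\cdot\|$ be the largest norm of a component. Then
\begin{equation}\label{bianchi}
\|QE(T)\|\le C\|T\|\,\|E(T)\| .
\end{equation}

Let $T'=T-hE(T)$. By (\ref{E}),
\begin{equation}\label{step}
\|E(T')\|\le\|E(T)-QhE(T)\|+C(\|T\|+\|T'\|)\,C_1\|E(T)\| .
\end{equation}
By (\ref{bianchi}), (\ref{step}) and Lemma \ref{homotopy}, there is $\delta\in(0,1)$, independent of $i$, such that $\|E(T')\|\le\frac12\|E(T)\|$ whenever $\|T\|,\|T'\|\le2\delta$.

We iterate with a parameter $\tau\in\C^a$, $|\tau|<\delta$:
$$T^{(0)}=-\tau,\qquad T^{(l+1)}=T^{(l)}-hE(T^{(l)}).$$
Here $E(T^{(0)})=\db z$. By (\ref{eps}) we may assume $2C_1\varepsilon\le\delta$. Induction then gives
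\begin{equation}\label{iteration}
\|E(T^{(l)})\|\le2^{-l}\varepsilon,\qquad\|T^{(l+1)}-T^{(l)}\|\le2^{-l}C_1\varepsilon .
\end{equation}
The map $h$ is complex linear and independent of $\tau$. So each $T^{(l)}$ is a holomorphic polynomial in $\tau$, with coefficients smooth on $B$.

Write the component of $z+T^{(l)}$ which contains no $\xi_j$ as
$$Z_l(p,\tau)=z(p)-\tau+G_l(p,\tau)\in\C^a .$$
By (\ref{iteration}), the $G_l$ converge uniformly and $|G_l|\le C\varepsilon$. Cauchy's estimate gives $|\partial_\tau G_l|\le\frac12$ for $|\tau|\le\delta/2$ and large $i$. Let $V=\{p\in B:|z(p)|<\delta/4\}$. For $p\in V$, the map $\tau\mapsto z(p)+G_l(p,\tau)$ is a contraction of the closed ball of radius $\delta/2$. Its fixed point $\pi_l(p)$ is smooth in $p$, and the maps $\pi_l$ converge uniformly to a map $\pi:V\to\C^a$ with $|\pi-z|\le C\varepsilon$.

We claim that $\pi$ is holomorphic. We have
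$$E_j=\db(z_j+T_j)+\sum_k(z_k+T_k)\partial_kT_j .$$
Hence, at a zero of $Z_l$, the component of $E(T^{(l)})$ which contains no $\xi_j$ is exactly $\db_pZ_l$. Apply $\db$ to the identity $Z_l(p,\pi_l(p))=0$. Since $Z_l$ is holomorphic in $\tau$,
$$(I-\partial_\tau G_l)\,\db\pi_l=\db_pZ_l,\qquad\text{and so}\qquad|\db\pi_l|\le C2^{-l}\varepsilon .$$
Thus $\db\pi=0$ in the sense of distributions, which proves the claim.

By (\ref{proper}) and $|\pi-z|\le C\varepsilon$, the map $\pi$ is proper over the ball $\{|\tau|<\delta/8\}$ for large $i$. As $i\to\infty$, the harmonic maps $\pi$ converge to $y$ uniformly, hence in $C^1$ near a regular point of $\{y=0\}$. So the image of $\pi$ contains an open subset of this ball. By Sard's theorem it contains a regular value, and by properness $\pi$ is a proper submersion onto a small ball around that value.
\end{proof}

\section{Asymptotic geometry of collapsed balls}

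In this section $(M,g,f)$ is a steady K\"ahler-Ricci soliton with $\Ric\ge0$ outside a compact set $\Omega$. We assume that it is not strongly $\kappa'$-noncollapsed for any $\kappa'>0$. Then there are balls $\mathcal B_i=B(x_i,r_i)$ with
\begin{equation}\label{balls}
R\le r_i^{-2}\ \text{on}\ \mathcal B_i,\qquad r_i^{-2n}\vol\mathcal B_i\to0 .
\end{equation}

\begin{lem}\label{ricci}
For large $i$, we have $0\le\Ric_{g(t)}\le r_i^{-2}g(t)$ on $\mathcal B_i\times[-r_i^2,0]$.
\end{lem}

\begin{proof}
We may assume that $g$ is not Ricci-flat, so that $R\ge c>0$ on $\Omega$. Outside $\Omega$ we have $0\le\Ric\le Rg$, and $R$ does not increase along $\nabla f$. It therefore suffices to show that $\varphi_s(\mathcal B_i)$ misses $\Omega$ for $0\le s\le r_i^2$. If $r_i^{-2}<c$, this follows from the monotonicity of $R$. Along the remaining indices $r_i$ is bounded, so (\ref{balls}) forces $x_i\to\infty$, and the assertion holds because $\nabla f$ is bounded.
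\end{proof}

By a \emph{blow-up} we mean a subsequence $(\mathcal B_i,\lambda_i^2g,q_i)$ with $\lambda_i(r_i-d(x_i,q_i))\to\infty$. It is admissible by Lemma \ref{ricci}.

\begin{lem}\label{product}
Some noncollapsed blow-up converges to $\RR^k\times K$, with $K$ compact and $k<2n$.
\end{lem}

\begin{proof}
Taking $q_i=x_i$ and letting $\lambda_ir_i\to\infty$ slowly, we get a collapsed blow-up. By a diagonal argument, a tangent cone of the limit of a blow-up is again the limit of a blow-up. So by (L1) some blow-up converges to $\RR^k$ with $k<2n$. Take the largest such $k$.

By (L4) there is a blow-up converging to $\RR^k\times K$, with $K$ compact and not a point. If it were collapsed, its limit would have a tangent cone $\RR^l$ with $l<2n$. This cone is the product of $\RR^k$ and a tangent cone of the length space $K$, which is unbounded. Hence $l>k$, contrary to the choice of $k$.
\end{proof}

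A \emph{local cover} of an admissible sequence $(N_i,q_i)$ is a sequence of pointed connected Riemannian coverings $(\hat N_i,\hat q_i)\to(B(q_i,A_i),q_i)$ with $A_i\to\infty$. It is again admissible. For $A<A_i$ the ball $B(\hat q_i,A)$ maps onto $B(q_i,A)$, so noncollapsing is inherited. The next lemma adapts the covering argument of Cheeger and Gromoll \cite{CG}.

\begin{lem}\label{cover}
Let a noncollapsed admissible sequence converge to $X=\RR^k\times K$ with $K$ compact. If $K^\reg$ has a nonzero parallel one-form, then some local cover converges to $\RR^{k'}\times K'$, with $K'$ compact and $k'>k$.
\end{lem}

\begin{proof}
Let $\theta:K\to S^1$ be given by Lemma \ref{K}(b), and regard it as a map on $X$. Choose Gromov-Hausdorff approximations $\Phi_i:B(q_i,A_i)\to X$ with $A_i\to\infty$. Averaging $\theta\circ\Phi_i$ with a partition of unity and normalizing, we get continuous maps $\theta_i:B(q_i,A_i)\to S^1$ with $\sup|\theta_i-\theta\circ\Phi_i|\to0$. Let $\hat N_i$ be a component of
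$$\{(p,s)\in B(q_i,A_i)\times\RR:\theta_i(p)=e^{\I s}\},$$
and define $\hat X$ from $\theta$ in the same way, with matching base points.

There is $\delta>0$ such that $\theta$, and $\theta_i$ for large $i$, oscillate by less than $1/10$ on balls of radius $\delta$. So all these coverings are isometric on balls of radius $\delta/4$. The maps $\Phi_i$ and their approximate inverses lift to maps which change $s$ by $o(1)$, and the lifts are approximately inverse to each other. They change distances less than $\delta/10$ by $o(1)$. Subdividing paths shows that they change all bounded distances by $o(1)$. Thus $\hat N_i\to\hat X$.

We have $\hat X=\RR^k\times\hat K$, where $\hat K\to K$ is an infinite cyclic covering because $\theta$ does not lift. A noncompact proper length space with a cocompact isometry group contains a line. By (L3), $\hat K=\RR^l\times K'$, where $l\ge1$ and $K'$ contains no line. Isometries preserve this splitting. Hence $K'$ has a cocompact isometry group, and must be compact.
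\end{proof}

Any sequence $N_i$ obtained from a blow-up by finitely many local covers comes with local biholomorphisms $\iota_i:N_i\to\mathcal B_i$, and with the Ricci flows $g_i(t)=\lambda_i^2\iota_i^*g(\lambda_i^{-2}t)$. The following is a parabolic form of Anderson's regularity argument \cite{An}.

\begin{lem}\label{flat}
If such a sequence converges to $\RR^{2n}$, then for every $A>0$,
$$\sup_{B(q_i,A)\times[-A^2,0]}|\Rm_{g_i(t)}|\to0 .$$
\end{lem}

\begin{proof}
By Lemma \ref{ricci}, on each bounded interval of nonpositive times $\Ric_{g_i(t)}$ is nonnegative and tends uniformly to zero. So the bi-Lipschitz constant between $g_i(t)$ and $g_i(0)$ tends to one. By volume convergence and volume comparison, all $g_i(t)$-balls of radius at most one, with center in $B(q_i,2A)$ and $t\in[-4A^2,0]$, have volume ratio uniformly converging to the Euclidean one.

On $\overline B(q_i,2A)\times[-4A^2,0]$ put
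$$\varrho(p,t)=\min\{2A-d_{g_i(0)}(q_i,p),\sqrt{t+4A^2}\},$$
and let $\varrho^2|\Rm|$ attain its maximum at $(p_i,t_i)$. Write $\varrho_i$ and $\mu_i$ for the values of $\varrho$ and $|\Rm|$ there. Then $|\Rm|\le4\mu_i$ on $B(p_i,\varrho_i/2)\times[t_i-\varrho_i^2/4,t_i]$.

Suppose $\varrho_i^2\mu_i\to\infty$. By Shi's local derivative estimates (see \cite{Ha}) and the volume bound, $(N_i,\mu_ig_i(t_i),p_i)$ converges smoothly to a complete Ricci-flat manifold with $|\Rm|=1$ at the base point. Its balls have exactly Euclidean volume, so it is flat. This is a contradiction.

As $A$ is arbitrary, the curvatures are locally uniformly bounded, and by Shi's estimates so are their derivatives. For any bounded sequence $t_i\le0$, the manifolds $(N_i,g_i(t_i),q_i)$ therefore converge to $\RR^{2n}$ smoothly. This proves the lemma.
\end{proof}

\section{Nonexistence of noncollapsed solitons with $\Ric>0$}

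The following proposition does not depend on Theorem \ref{DZh}.

\begin{prop}\label{weakstrong}
Let $(M,g,f)$ be a steady K\"ahler-Ricci soliton with $\Ric\ge0$ outside a compact set, which satisfies {\rm(\ref{parabolic})}. Then either it is strongly $\kappa'$-noncollapsed for some $\kappa'>0$, or alternative {\rm(b)} of Theorem \ref{dichotomy} holds.
\end{prop}

\begin{proof}
Suppose that it is not strongly noncollapsed. Lemma \ref{product} gives a noncollapsed blow-up $(\mathcal B_i,\lambda_i^2g,q_i)$ converging to $\RR^{k_0}\times K_0$, with $K_0$ compact and $k_0<2n$. Apply Lemma \ref{cover} repeatedly. The Euclidean factor grows at each step, so after at most $2n$ steps we reach a sequence $N_i\to\RR^k\times K$, where $K$ is compact and $K^\reg$ has no nonzero parallel one-form.

We claim that $K$ is not a point. Otherwise $N_i\to\RR^{2n}$. Fix $A>0$. The $A$-ball about the base point of $N_i$ maps onto $B_g(q_i,A/\lambda_i)$. So by Lemma \ref{flat}, the latter ball satisfies the curvature hypothesis of (\ref{parabolic}) for large $i$. Volume convergence gives
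$$\kappa A^{2n}\le(2A)^{k_0}\,\vol K_0^\reg ,$$
which is false for large $A$. This proves the claim.

Now Theorem \ref{stability} applies. For one large $i$ we obtain an open set $U\subset N_i$, a local biholomorphism $\iota:U\to\mathcal B_i$, and a proper holomorphic submersion of $U$ onto a ball in $\C^{n-m}$, with $m\ge2$. The fibers are compact and K\"ahler, with trivial normal bundle. The Ricci form of $M$ is exact, so their real first Chern classes vanish.

Since $\nabla^2f=\Ric\ge0$ on $\mathcal B_i$, the function $f\circ\iota$ is plurisubharmonic. It is therefore locally constant on each fiber, and its Levi form vanishes there. This means that $\Ric(v,v)=0$ for every $v$ tangent to the image of a fiber. As $\Ric\ge0$, these vectors lie in the kernel of $\Ric$. So the rank of $\Ric$ is at most $2n-2m$ on the open set $\iota(U)$. The metric $g$ is a time slice of an eternal Ricci flow, and hence is real analytic \cite{Kt}. The rank bound therefore holds on all of $M$.
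\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
If (b) fails, then $g$ is strongly $\kappa'$-noncollapsed by Proposition \ref{weakstrong}, and Ricci-flat by Theorem \ref{DZh}. Since $R=0$, every ball of radius $r$ has volume at least $\kappa'r^{2n}$. This is (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In both alternatives of Theorem \ref{dichotomy} the Ricci tensor is degenerate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from $m\ge2$. For (ii), let $F$ be a fiber in alternative (b). Then $\iota|_F$ is a holomorphic immersion of a compact manifold, so $M$ is not Stein. Also $\int_F\iota^*\omega^m>0$ with $m\ge2$, so $\omega\wedge\omega$ is not exact. Under either hypothesis, noncollapsing therefore implies (a). The converse follows from volume comparison.
\end{proof}

\section{Appendix}

We check that the rank bound in Corollary \ref{cor} is optimal, following the product construction of \cite[Appendix A]{DZh}. Let $\Sigma$ be Hamilton's cigar soliton and let $S$ be a K3 surface with a Ricci-flat K\"ahler metric.

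\begin{prop}
For $n\ge3$, the steady K\"ahler-Ricci soliton $\Sigma^{n-2}\times S$ is $\kappa$-noncollapsed for some $\kappa>0$. Its Ricci tensor is nonnegative and has real rank $2n-4$ everywhere.
\end{prop}

\begin{proof}
The statement on the Ricci tensor holds because $\Sigma$ is positively curved. A ball of radius $r>{\rm diam}\,S$ contains a copy of $S$, which is not flat. Hence $|\Rm|\le r^{-2}$ on $B(x,r)$ forces
$$r\le r_0:=\max\big\{{\rm diam}\,S,\ (\max_S|\Rm|)^{-1/2}\big\}.$$
The product has bounded curvature and injectivity radius bounded below. So the volume ratios of balls of radius at most $r_0$ have a positive lower bound.
\end{proof}

\begin{thebibliography}{CDM}

\bibitem[AGS]{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).

\bibitem[An]{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

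\bibitem[AC]{AC} V. Apostolov and C. Cifarelli, \emph{Hamiltonian $2$-forms and new explicit Calabi-Yau metrics and gradient steady K\"ahler-Ricci solitons on $\C^n$}, arXiv:2305.15626.

\bibitem[BL]{BL} J.-M. Bismut and G. Lebeau, \emph{Complex immersions and Quillen metrics}, Publ. Math. IH\'ES 74 (1991).

\bibitem[Bl]{Bl} J. Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes 50 (2010).

\bibitem[Ca]{Ca} H.-D. Cao, \emph{Existence of gradient K\"ahler-Ricci solitons}, in Elliptic and Parabolic Methods in Geometry, A K Peters, 1996.

\bibitem[CC1]{CC1} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CC2]{CC2} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below, I, II}, J. Differential Geom. 46 (1997) and 54 (2000).

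\bibitem[CG]{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem[Ch]{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem[CDM]{CDM} B. Chow, Y. Deng and Z. Ma, \emph{On four-dimensional steady gradient Ricci solitons that dimension reduce}, Adv. Math. 403 (2022).

\bibitem[DZh]{DZh} Y. Deng and J. Zhang, \emph{Ricci flatness of strongly $\kappa$-noncollapsed steady gradient K\"ahler-Ricci solitons}, arXiv:2612.48628.

\bibitem[DZ1]{DZ1} Y. Deng and X. Zhu, \emph{Asymptotic behavior of positively curved steady Ricci solitons}, Trans. Amer. Math. Soc. 370 (2018), 2855--2877.

\bibitem[DZ2]{DZ2} Y. Deng and X. Zhu, \emph{Rigidity of $\kappa$-noncollapsed steady K\"ahler-Ricci solitons}, Math. Ann. 377 (2020), 847--861.

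\bibitem[Gi]{Gi} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem[Ha]{Ha} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry 2 (1995), 7--136.

\bibitem[JLZ]{JLZ} R. Jiang, H. Li and H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).

\bibitem[KW]{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[Ko]{Ko} K. Kodaira, \emph{On stability of compact submanifolds of complex manifolds}, Amer. J. Math. 85 (1963).

\bibitem[Kt]{Kt} B. Kotschwar, \emph{A local version of Bando's theorem on the real-analyticity of solutions to the Ricci flow}, Bull. London Math. Soc. 45 (2013).

\bibitem[Ku]{Ku} M. Kuranishi, \emph{New proof for the existence of locally complete families of complex structures}, Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965.

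\bibitem[Li]{Li} Y. Li, \emph{Ancient solutions to the K\"ahler Ricci flow}, arXiv:2008.06951.

\bibitem[Pe]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SC]{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).

\end{thebibliography}

\end{document}
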